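\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\scal}[2]{\left\langle #1, #2 \right\rangle}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{definition}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{ex}{Example}
\newtheorem{defi}{Definition}
\newtheorem*{que*}{Question}

\title{On the dimension-free stability of the Brunn-Minkowski inequality for general measures with applications to correlation and isoperimetric-type inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove stability estimates for the Brunn-Minkowski and Pr\'ekopa-Leindler inequalities with constants that do not depend on the dimension. In particular, any two convex bodies $K,L\subset\R^n$ of volume one satisfy
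\[
\vol_n(K+L)^{1/n}\geq 2+c\Big(1-\max_{x\in\R^n}\vol_n(K\cap(x+L))^{1/n}\Big)^{8},
\]
where $c>0$ is an absolute constant. A conjecture of Dar predicts such an inequality with exponent $2$. The main theorem is a functional version, in which one function is log-concave and the other is arbitrary. Combining it with the recently announced log-Brunn-Minkowski inequality, we obtain a dimension-free remainder term in the $1/n$-concavity of even log-concave measures on symmetric convex bodies.

We also deduce a stability estimate for the Pr\'ekopa-Leindler inequality with polynomial dependence on $n$, a subexponential correlation inequality for all even log-concave measures, and a quantitative form of Minkowski's first inequality for measures.
\end{abstract}

\section{Introduction}

For convex bodies $K,L\subset\R^n$ the Brunn-Minkowski inequality reads
\begin{equation}\label{BM}
\vol_n(K+L)^{1/n}\geq\vol_n(K)^{1/n}+\vol_n(L)^{1/n},
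\end{equation}
and equality forces $K$ and $L$ to be homothetic. The inequality is the same in every dimension, and it does not change when $K,L$ are replaced by their Cartesian powers. It is natural to look for a stability estimate with the same property. For bodies of volume one put
\[
\delta(K,L)=\frac1n\log\vol_n\Big(\frac{K+L}{2}\Big),\qquad \omega(K,L)=\max_{x\in\R^n}\vol_n(K\cap(x+L))^{1/n}.
\]
Both quantities are invariant under Cartesian powers. We have $\delta\geq0$ and $\omega\leq1$, and $\delta=0$ implies $\omega=1$. The question is whether $\omega\to1$ as $\delta\to0$, \emph{uniformly in $n$}.

A positive answer is predicted by a conjecture of Dar \cite{D}, which for bodies of volume one states that
\begin{equation}\label{Dar}
\vol_n(K+L)^{1/n}\geq\omega(K,L)+\omega(K,L)^{-1}.
\end{equation}
This would give $1-\omega\leq C\sqrt\delta$. Xi and Leng \cite{XL} proved the conjecture in the plane. As far as we know, even the qualitative statement has been open in high dimensions.

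Figalli, Maggi and Pratelli \cite{FMP} proved that $1-\omega^n\leq C(n)\sqrt\delta$ for small $\delta$, with $C(n)$ polynomial in $n$. The constant was improved by Segal \cite{Se}, who also related the problem to Dar's conjecture, and by Kolesnikov and Milman \cite{KM}. However, $C(n)$ must be at least of order $n$ (see Example \ref{ex1}), so no estimate of this form says anything when $\delta\gg n^{-2}$. Larger deficits were studied by Eldan and Klartag \cite{EK}, whose conclusions concern inertia matrices and the Wasserstein distance rather than the overlap. Finally, for centered bodies one has $\vol_n(K)\vol_n(L)\leq\vol_n(K\cap L)\vol_n(K+L)$, by Rogers and Shephard \cite{RS} in the symmetric case and by Milman, Nakamura and Tsuji \cite{MNT} in general. This gives the dimension-free bound $\omega\geq e^{-\delta}/2$, which does not tend to $1$.

The same question arises for general measures. Following Gardner and Zvavitch \cite{GZ}, Livshyts, Marsiglietti, Nayar and Zvavitch \cite{LMNZ} asked whether every measure $\mu$ with an even log-concave density satisfies
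\begin{equation}\label{dimBM}
\mu(\lambda A+(1-\lambda)B)^{1/n}\geq\lambda\mu(A)^{1/n}+(1-\lambda)\mu(B)^{1/n}
\end{equation}
for symmetric convex bodies $A,B$ and $\lambda\in[0,1]$. They showed (\cite[Proposition 1]{LMNZ}) that \eqref{dimBM} follows from the log-Brunn-Minkowski inequality
\begin{equation}\label{logBM}
\mu(A\odot_\lambda B)\geq\mu(A)^\lambda\mu(B)^{1-\lambda},\qquad A\odot_\lambda B=\{x:\ \scal{x}{v}\leq h_A^\lambda(v)h_B^{1-\lambda}(v)\ \text{for all } v\},
\end{equation}
where $h_A$ is the support function of $A$. Inequality \eqref{dimBM} was proved for the Gaussian measure by Eskenazis and Moschidis \cite{EM}, and for rotationally invariant measures by Cordero-Erausquin and Rotem \cite{CR}. For the volume, \eqref{logBM} was conjectured by B\"or\"oczky, Lutwak, Yang and Zhang \cite{BLYZ}, and a proof in all dimensions is given in a recent preprint of OpenAI \cite{O}. By a theorem of Saroglou \cite{Sa}, this yields \eqref{logBM}, and hence \eqref{dimBM}, for all even log-concave measures. It remains to understand which pairs of sets are close to equality.

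In this paper we prove dimension-free stability in all these settings. The letters $C,c$ denote positive absolute constants, whose values may change from line to line. For a function $f$ on $\R^n$, $r>0$ and $u\in\R^n$ we write
\[
f_{r,u}(y)=r^{-n}f\Big(\frac{y-u}{r}\Big).
\]

\begin{defi}
Let $f,g$ be probability densities on $\R^n$ and let $\delta>0$. We say that the pair $(f,g)$ is \emph{$\delta$-extremal} if there is a measurable function $h:\R^n\to[0,\infty)$ such that
\begin{equation}\label{hyp}
h\Big(\frac{x+y}{2}\Big)\geq\sqrt{f(x)g(y)}\quad\text{for all }x,y\in\R^n,\qquad\int h\leq e^{\delta n}.
\end{equation}
\end{defi}

\noindent The Pr\'ekopa-Leindler inequality \cite{P}, \cite{Le} says that the first condition in \eqref{hyp} implies $\int h\geq1$. Our main result is the following.

\begin{thm}\label{main}
Let $\delta\in(0,1]$ and let $(f,g)$ be a $\delta$-extremal pair on $\R^n$, where $f$ is log-concave. Put $\eta=\delta^{1/8}$, or $\eta=\delta^{1/6}$ if $f$ is even.
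\begin{itemize}
\item[(a)] With $r=1+12\eta$ we have
\begin{equation}\label{concl}
\sup_{u\in\R^n}\int\sqrt{f_{r,u}\,g}\;\geq e^{-Cn\eta}.
\end{equation}
\item[(b)] If $g$ is also log-concave, then \eqref{concl} holds with $r=1$. If in addition $f$ and $g$ are even, then $\int\sqrt{fg}\geq e^{-Cn\eta}$.
\end{itemize}
\end{thm}

\noindent For the Lebesgue measure this answers the question above, with no symmetry assumption.

\begin{thm}\label{volume}
Let $K,L\subset\R^n$ be convex bodies and let $\bar K,\bar L$ be their dilates of volume one. Then
\[
\vol_n(K+L)^{1/n}\geq\vol_n(K)^{1/n}+\vol_n(L)^{1/n}+c\,\min\{\vol_n(K),\vol_n(L)\}^{1/n}\big(1-\omega(\bar K,\bar L)\big)^8 .
\]
Moreover, let $E$ be any compact set with $\vol_n(E)=\vol_n(K)$ and $\vol_n(\frac{K+E}{2})\leq e^{\delta n}\vol_n(K)$, where $\delta\in(0,1]$. Then some translate of $(1+12\delta^{1/8})K$ covers at least an $e^{-Cn\delta^{1/8}}$ fraction of $E$.
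\end{thm}

\noindent For general measures we get the next statement.

\begin{thm}\label{measure}
Let $\mu$ be a measure on $\R^n$ with an even log-concave density, let $A,B$ be symmetric convex sets of finite positive measure, and let $\delta\in(0,1]$. Then
\[
\mu\Big(\frac{A+B}{2}\Big)\leq e^{\delta n}\sqrt{\mu(A)\mu(B)}\quad\Longrightarrow\quad\mu(A\cap B)\geq e^{-Cn\delta^{1/6}}\sqrt{\mu(A)\mu(B)} .
\]
\end{thm}

In \eqref{dimBM} equality can occur for dilates, so the larger set has to be shrunk before the two sets are compared.

\begin{defi}\label{defDelta}
For symmetric convex bodies $A,B$ with $a=\mu(A)^{1/n}$ and $b=\mu(B)^{1/n}$ we put
\[
m=\min\{a,b\},\qquad\Delta_\mu(A,B)=1-\frac1m\,\mu\Big(\frac maA\cap\frac mbB\Big)^{1/n}\in[0,1].
\]
\end{defi}

\begin{thm}\label{dimstab}
Let $\mu$ be a non-zero measure on $\R^n$ with an even log-concave density. For all symmetric convex bodies $A,B$ and all $\lambda\in[0,1]$,
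\[
\mu(\lambda A+(1-\lambda)B)^{1/n}\geq\lambda\mu(A)^{1/n}+(1-\lambda)\mu(B)^{1/n}+c\,\min\{\lambda,1-\lambda\}\,m\,\Delta_\mu(A,B)^{12}.
\]
\end{thm}

Theorem \ref{dimstab} uses \eqref{logBM}, and therefore depends on the preprint \cite{O}. Theorems \ref{main}, \ref{volume} and \ref{measure} do not. We stress that we do not prove Dar's conjecture, and that we do not expect our exponents to be optimal. What we obtain is its dimension-free character, with the power $8$ in place of $2$.

The rest of the paper is arranged as follows. Section \ref{sec2} contains the proof of Theorem \ref{main}. The other three theorems are derived in Section \ref{sec3}, and Section \ref{sec4} is devoted to applications. We close with examples and open questions.

\section{Proof of Theorem \ref{main}}\label{sec2}

The idea is to transport $f$ to $g$ together with a noisy observation of each of them. Near-equality forces the two noises to be almost equal. Hence, once the observation is fixed, the transport is close to a translation. In a suitable Euclidean structure, fixing the observation costs only a factor $e^{-Cn\eta}$, and the remaining error can be absorbed by a small dilation.

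The transport is Knothe's map \cite{K}. The gain of a quadratic transport cost from a Gaussian factor is a familiar feature of transport proofs of the Pr\'ekopa-Leindler inequality, see \cite{CMS}. The use of Gaussian observations to exploit a deficit is in the spirit of Eldan and Mikulincer's work \cite{EMi} on the Shannon-Stam inequality. The Euclidean structure comes from the following theorem, where $N(S,T)$ is the least number of translates of $T$ that cover $S$.

\vspace{0.3cm}
\noindent{\bf Pisier's theorem,} \cite[Chapter 7]{Pi}: For every $p\in(0,2)$ there is a constant $C_p$ such that for every symmetric convex body $D\subset\R^n$ one can find a centered ellipsoid $\mathcal E$ with
\[
\max\{N(D,s\mathcal E),\,N(\mathcal E,sD)\}\leq\exp(C_p\,n\,s^{-p}),\qquad s\geq1.
\]

\vspace{0.1cm}
Let $\gamma_t(w)=(2\pi t^2)^{-n/2}e^{-|w|^2/2t^2}$. We call a density \emph{regular} if it is the convolution of a probability measure with a non-degenerate Gaussian density. This class is invariant under invertible affine changes of variables.

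\begin{prop}\label{prop}
Part (a) of Theorem \ref{main} holds if $f,g$ are regular and $n\delta\geq1$.
\end{prop}

\noindent We first explain why this is enough.

\begin{proof}[Proof of Theorem \ref{main}]
Assume first that $n\delta\geq1$. The Pr\'ekopa-Leindler inequality shows that \eqref{hyp} is preserved when $f,g,h$ are all convolved with $\gamma_\e$, and that $f*\gamma_\e$ is log-concave. Evenness is preserved too. For probability densities we have
\[
\Big|\int\sqrt{fg}-\int\sqrt{\tilde f\tilde g}\,\Big|\leq\|f-\tilde f\|_1^{1/2}+\|g-\tilde g\|_1^{1/2}.
\]
So we may apply Proposition \ref{prop} and let $\e\to0$, the convergence being uniform in $u$.

In general, choose $N$ with $Nn\delta\geq1$. The pair $(f^{\otimes N},g^{\otimes N})$ is $\delta$-extremal on $\R^{Nn}$, and the left-hand side of \eqref{concl} for this pair is the $N$-th power of the one for $(f,g)$. Taking the $N$-th root proves (a).

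Now let $g$ be log-concave. After a modification on a null set, $g$ attains its maximum at some point $y_0$. Put $y'=(y+(r-1)y_0)/r$ and $u'=(u+(r-1)y_0)/r$. Then $g(y')\geq g(y)$ and $(y-u)/r=y'-u'$. Hence
\[
\int\sqrt{f(y'-u')g(y')}\dd y'\geq r^{-n/2}\int\sqrt{f_{r,u}\,g}\;\geq e^{-6n\eta}\int\sqrt{f_{r,u}\,g}.
\]
If $f$ and $g$ are even, the left-hand side is an even log-concave function of $u'$, so it is largest at $u'=0$. This proves (b).
\end{proof}

We now construct the transport. Let $f,g$ be regular and fix $t>0$. Consider the probability densities
\[
F(z,x)=f(x)\gamma_t(z-x),\qquad G(z',y)=g(y)\gamma_t(z'-y)
\]
on $\R^{2n}$. They are regular as well, so all their marginals are smooth and positive. Let $\Theta(z,x)=(z',y)$ be the Knothe map from $F$ to $G$, with the coordinates of $z$ taken first. It is a smooth triangular map whose diagonal partial derivatives are positive. We denote these derivatives by $e^{\sigma_1},\ldots,e^{\sigma_{2n}}$. Then
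\begin{equation}\label{MA}
F=(G\circ\Theta)\,e^{\sigma_1+\cdots+\sigma_{2n}}.
\end{equation}
The point $z'$ depends only on $z$. For fixed $z$ the map $x\mapsto y$ is injective, with Jacobian $e^{\sigma_{n+1}+\cdots+\sigma_{2n}}$. We regard
\[
w=z-x,\qquad w'=z'-y,\qquad Q=\frac{|w-w'|^2}{8t^2}+\sum_{i=1}^{2n}\log\cosh\frac{\sigma_i}{2}
\]
as functions of $(z,x)$.

\begin{lem}\label{coupling}
If $(f,g)$ is $\delta$-extremal, then $\int e^{Q}F\leq e^{\delta n}$.
\end{lem}

\begin{proof}
Let $H(z,x)=h(x)\gamma_t(z-x)$, so that $\int H=\int h$. The map $\Xi=(\mathrm{id}+\Theta)/2$ is triangular with positive diagonal derivatives, and therefore injective. By \eqref{hyp} and the identity
\[
\gamma_t\Big(\frac{w+w'}{2}\Big)=\sqrt{\gamma_t(w)\gamma_t(w')}\;e^{|w-w'|^2/8t^2},
\]
we have $H\circ\Xi\geq\sqrt{F\cdot(G\circ\Theta)}\,e^{|w-w'|^2/8t^2}$. Using \eqref{MA} we obtain
\[
\int H\geq\int(H\circ\Xi)\prod_{i=1}^{2n}\frac{1+e^{\sigma_i}}{2}\geq\int F\,e^{|w-w'|^2/8t^2}\prod_{i=1}^{2n}\frac{1+e^{\sigma_i}}{2e^{\sigma_i/2}}=\int e^QF. \qedhere
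\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
Note that $\sqrt\delta\leq\eta\leq1$ and $n\eta\geq1$.

\emph{Step 1. Normalization.} The statement is invariant under translations of $f$, so we may assume that $f$ attains its maximum at $0$. For even $f$ this is automatic. The set
\[
T=\{x:\ f(x)\geq e^{-6n}f(0)\}
\]
is a convex body containing $0$. Since $\sqrt{f(0)f(x)}\leq f(x/2)$, we have
\begin{equation}\label{tail}
\int_{\R^n\setminus T}f\leq e^{-3n}\int\sqrt{f(0)f(x)}\dd x\leq(2e^{-3})^n\leq\frac1{10}.
\end{equation}
Apply Pisier's theorem to $D=T-T$ with $p=4/3$. After a linear change of variables in $f,g,h$ we may assume that $\mathcal E$ is the Euclidean ball of radius $\sqrt n$. Put
\[
s=\eta^{-3/4},\qquad t=\eta^{-5/4}.
\]
Then $s^2/t^2=\eta$, $st=\eta^{-2}$, and
\begin{equation}\label{cover}
N(D,s\mathcal E)\leq e^{Cn\eta},\qquad N(\mathcal E,sD)\leq e^{Cn\eta}.
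\end{equation}
As $T\subseteq D$, there are a set $\mathcal N\subset\R^n$ with at most $e^{Cn\eta}$ points and a measurable map $\pi:T\to\mathcal N$ such that $|x-\pi(x)|\leq s\sqrt n$ on $T$.

\emph{Step 2. Good pairs.} Let $\Theta$ be the transport constructed above, for this value of $t$. We call $(z,x)$ \emph{good} if
\[
Q\leq4n\delta,\qquad x\in T,\qquad|w|\leq4t\sqrt n,\qquad\scal{w}{x-\pi(x)}\leq4ts\sqrt n .
\]
Under the density $F$, the vectors $x$ and $w$ are independent, with densities $f$ and $\gamma_t$. By Lemma \ref{coupling} the first condition fails with probability at most $e^{-3n\delta}\leq e^{-3}$. The second is covered by \eqref{tail}, and each of the last two fails with probability at most $1/16$ by Chebyshev's inequality. Thus the good pairs have probability at least $1/2$.

For every real $v$ we have $\log\cosh v\geq\frac13\min\{v^2,|v|\}$, and hence $|v|\leq\sqrt\delta+3\delta^{-1/2}\log\cosh v$. Every good pair therefore satisfies
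\begin{equation}\label{good}
|w-w'|\leq6t\sqrt{n\delta},\qquad\sum_{i=1}^{2n}|\sigma_i|\leq28n\sqrt\delta .
\end{equation}
Moreover, $|w'|^2-|w|^2\geq-2|w||w-w'|\geq-48t^2n\sqrt\delta$. So \eqref{MA} gives
\begin{equation}\label{gf}
g(y)=f(x)\,\frac{\gamma_t(w)}{\gamma_t(w')}\,e^{-\sigma_1-\cdots-\sigma_{2n}}\geq e^{-52n\sqrt\delta}f(x).
\end{equation}

\emph{Step 3. Fixing the observation.} For a good pair we have $z-\pi(x)=w+(x-\pi(x))$, and
\[
\frac{\gamma_t(z-x)}{\gamma_t(z-\pi(x))}=\exp\Big(\frac{2\scal{w}{x-\pi(x)}+|x-\pi(x)|^2}{2t^2}\Big)\leq e^{4\sqrt{n\eta}+n\eta/2}\leq e^{5n\eta}.
\]
Let $\Omega_z=\{x:\ (z,x)\text{ is good}\}$. Then
\[
\frac12\leq\int\int_{\Omega_z}f(x)\gamma_t(z-x)\dd x\dd z\leq e^{5n\eta}\sum_{q\in\mathcal N}\int\gamma_t(z-q)\Big(\int_{\Omega_z}f\Big)\dd z\leq e^{5n\eta}\,|\mathcal N|\,\sup_z\int_{\Omega_z}f .
\]
Hence we can fix $z$ with $\int_{\Omega_z}f\geq e^{-Cn\eta}$. This also fixes $z'$, and $y=y(x)$ becomes a function of $x$ alone.

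\emph{Step 4. Fixing the translation.} We claim that there are $u\in\R^n$ and a measurable set $\Omega\subseteq\Omega_z$ such that
\begin{equation}\label{claim}
\int_\Omega f\geq e^{-Cn\eta},\qquad y(x)-x\in u+12\eta T\quad\text{for all }x\in\Omega .
\end{equation}
We have $y(x)-x=(z'-z)+(w-w')$. By \eqref{good}, for $x\in\Omega_z$ this vector lies in a fixed translate of $6t\sqrt\delta\,\mathcal E$. By \eqref{cover}, that ball is covered by $e^{Cn\eta}$ translates of $6\eta^{-2}\sqrt\delta\,D$. So there are $u_0$ and $\Omega'\subseteq\Omega_z$ with $\int_{\Omega'}f\geq e^{-Cn\eta}$ and
\[
y(x)-x-u_0\in6\eta^{-2}\sqrt\delta\,D,\qquad x\in\Omega'.
\]
If $f$ is even, then $D=2T$ and $\sqrt\delta=\eta^3$, and \eqref{claim} follows.

In the general case $\sqrt\delta=\eta^4$. For $x\in\Omega'$ we can then write $y(x)-x-u_0=6\eta^2(k_1-k_2)$ with $k_1,k_2\in T$. Let $v$ be uniformly distributed in $-(6\eta^2+\eta)T$. This set contains $-6\eta^2k_2-\eta T$, and whenever $v$ falls into this subset we have
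\[
y(x)-x-u_0-v\in(6\eta^2+\eta)T\subseteq12\eta T.
\]
For each $x\in\Omega'$ this happens with probability at least $(1+6\eta)^{-n}$. By Fubini's theorem, \eqref{claim} holds with $u=u_0+v$ for some $v$.

\emph{Step 5. Absorbing the error.} Let $r=1+12\eta$. For $x\in\Omega$ write $y(x)-u=x+(r-1)k$ with $k\in T$. Since $f(k)\geq e^{-6n}f(0)\geq e^{-6n}f(x)$, log-concavity gives
\[
f\Big(\frac{y(x)-u}{r}\Big)\geq f(x)^{1/r}f(k)^{1-1/r}\geq e^{-72n\eta}f(x).
\]
By \eqref{good}, the Jacobian of the injective map $x\mapsto y(x)$ is at least $e^{-28n\sqrt\delta}$ on $\Omega$. Changing variables and using \eqref{gf} and \eqref{claim}, we conclude that
\[
\int\sqrt{f_{r,u}\,g}\;\geq r^{-n/2}\,e^{-36n\eta}\,e^{-26n\sqrt\delta}\,e^{-28n\sqrt\delta}\int_\Omega f\geq e^{-Cn\eta}. \qedhere
\]
\end{proof}

\begin{rem}\label{r1}
One can run the same proof with any $p<2$, taking $s=\eta^{-1/p}$ and $t=s/\sqrt\eta$. This allows any exponent below $1/7$ in place of $1/8$, and any exponent below $1/5$ in place of $1/6$. The constants then depend on the exponent.
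\end{rem}

\section{Proofs of Theorems \ref{volume}, \ref{measure} and \ref{dimstab}}\label{sec3}

We shall use the following elementary fact. If $d$ is concave on $[0,1]$ and $d(0)=d(1)=0$, then
\begin{equation}\label{conc}
2\min\{\lambda,1-\lambda\}\,d(1/2)\leq d(\lambda)\leq2d(1/2),\qquad\lambda\in[0,1].
\end{equation}

\begin{proof}[Proof of Theorem \ref{volume}]
The second assertion is Theorem \ref{main}(a), applied to the uniform densities on $K$ and $E$ and to $h=\1_{(K+E)/2}/\vol_n(K)$.

For the first one, let $d(\lambda)=\vol_n(\lambda\bar K+(1-\lambda)\bar L)^{1/n}-1$, which is concave by \eqref{BM}. The pair $(\1_{\bar K},\1_{\bar L})$ is $\delta$-extremal for every $\delta>d(1/2)$. If $d(1/2)<1$, Theorem \ref{main}(b) gives $1-\omega(\bar K,\bar L)\leq Cd(1/2)^{1/8}$. If $d(1/2)\geq1$, this bound is trivial. Now let $a=\vol_n(K)^{1/n}$, $b=\vol_n(L)^{1/n}$ and $\lambda=a/(a+b)$. By \eqref{conc},
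\[
\vol_n(K+L)^{1/n}=(a+b)(1+d(\lambda))\geq a+b+2\min\{a,b\}\,d(1/2). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{measure}]
Let $\varphi$ be the density of $\mu$. Apply Theorem \ref{main}(b) to the even log-concave densities $f=\1_A\varphi/\mu(A)$ and $g=\1_B\varphi/\mu(B)$, with $h=\1_{(A+B)/2}\,\varphi/\sqrt{\mu(A)\mu(B)}$.
\end{proof}

The proof of Theorem \ref{dimstab} splits into two cases. If the two sets have almost the same measure, Theorem \ref{measure} applies directly. Otherwise we revisit the proof of \cite[Proposition 1]{LMNZ}. It shows that near-equality makes the density almost constant on both sets, which reduces the problem to the Lebesgue measure.

\begin{proof}[Proof of Theorem \ref{dimstab}]
Multiplying $\mu$ by a constant, we may assume that its density is $e^{-V}$, where $V$ is even and convex, and $V\geq V(0)=0$. We may also assume that $a\leq b$. Put
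\[
\theta=\frac ab,\qquad\e=\frac{1-\theta}{1+\theta},\qquad\tau=1-\e^2=\frac{4\theta}{(1+\theta)^2},\qquad\Delta=\Delta_\mu(A,B)=1-\frac{\mu(A\cap\theta B)^{1/n}}{a}.
\]
By \eqref{dimBM}, the function $d(\lambda)=\mu(\lambda A+(1-\lambda)B)^{1/n}-\lambda a-(1-\lambda)b$ is concave. In view of \eqref{conc}, it suffices to prove that
\begin{equation}\label{goal}
\delta>0\ \text{ and }\ d(1/2)\leq a\delta\quad\Longrightarrow\quad\Delta\leq C\delta^{1/12}.
\end{equation}
Since $\Delta\leq1$, we may assume that $\delta\leq1/100$. Replacing $\mu,A,B$ by $\mu^{\otimes N},A^N,B^N$ does not change $a,b,d$ or $\Delta$, so we may also assume that $n\delta\geq1$.

\emph{Case 1: $\e^2\leq\sqrt\delta$.} Since $\sqrt{ab}=\frac{a+b}{2}\sqrt{1-\e^2}$, we have
\[
\mu\Big(\frac{A+B}{2}\Big)^{1/n}\leq\frac{a+b}{2}(1+\delta)\leq\sqrt{ab}\;e^{\e^2+\delta}\leq\sqrt{ab}\;e^{2\sqrt\delta}.
\]
Theorem \ref{measure} gives $\mu(A\cap B)^{1/n}\geq ae^{-C\delta^{1/12}}$. The density of $\mu$ is non-increasing along rays, so
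\[
\mu(A\cap\theta B)\geq\mu(\theta(A\cap B))\geq\theta^n\mu(A\cap B).
\]
As $\theta\geq1-2\e\geq1-2\delta^{1/4}$, this proves \eqref{goal}.

\emph{Case 2: $\e^2>\sqrt\delta$.} Consider the convex combination $W=(A+\theta B)/(1+\theta)$ of $A$ and $B$. By the upper bound in \eqref{conc},
\begin{equation}\label{W}
\mu(W)^{1/n}\leq\frac{2a}{1+\theta}+2a\delta\leq\frac{2a}{1+\theta}\,e^{2\delta}=\sqrt{\tau ab}\;e^{2\delta}.
\end{equation}
The inequality between the arithmetic and geometric means shows that $W$ contains the set
\[
\sqrt\tau\,(A\odot_{1/2}B)=(\tau A)\odot_{1/2}B=A\odot_{1/2}(\tau B).
\]
Hence \eqref{logBM} and \eqref{W} give $\mu(\tau A)\leq\tau^ne^{4n\delta}\mu(A)$ and $\mu(\tau B)\leq\tau^ne^{4n\delta}\mu(B)$. On the other hand, $V(\tau x)\leq\tau V(x)$, so $\mu(\tau A)\geq\tau^n\int_Ae^{\e^2V}\dd\mu$, and similarly for $B$. Therefore
\[
\int_Ae^{\e^2V}\dd\mu\leq e^{4n\delta}\mu(A),\qquad\int_Be^{\e^2V}\dd\mu\leq e^{4n\delta}\mu(B).
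\]
Let $S=\{V\leq5n\sqrt\delta\}$, which is a symmetric convex set. By Markov's inequality $\mu(A\setminus S)\leq e^{-n\delta}\mu(A)\leq\mu(A)/2$, and the same holds for $B$. Put $A_1=A\cap S$ and $B_1=\theta(B\cap S)$. Since $V\geq0$, both sets have volume at least $a^n/2$.

The set $(A_1+B_1)/(1+\theta)$ is contained in $W\cap S$, where the density of $\mu$ is at least $e^{-5n\sqrt\delta}$. So \eqref{W} yields
\[
\vol_n\Big(\frac{A_1+B_1}{2}\Big)\leq\Big(\frac{1+\theta}{2}\Big)^ne^{5n\sqrt\delta}\mu(W)\leq a^ne^{5n\sqrt\delta+2n\delta}\leq e^{6n\sqrt\delta}\sqrt{\vol_n(A_1)\vol_n(B_1)}.
\]
By Theorem \ref{measure} for the Lebesgue measure, $\vol_n(A_1\cap B_1)\geq\frac12a^ne^{-Cn\delta^{1/12}}$. Finally, $A_1\cap B_1\subseteq A\cap\theta B\cap S$, so
\[
\mu(A\cap\theta B)\geq e^{-5n\sqrt\delta}\vol_n(A_1\cap B_1)\geq a^ne^{-Cn\delta^{1/12}}.
\]
This proves \eqref{goal}.
\end{proof}

\section{Applications}\label{sec4}

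Our first application concerns the usual $L_1$-stability of the Pr\'ekopa-Leindler inequality. For log-concave functions, B\"or\"oczky and De \cite{BD} proved an estimate of order $C^nn^n\e^{1/19}$. The optimal power of $\e$ was obtained by Figalli, van Hintum and Tiba \cite{FHT}, for arbitrary functions and with a constant depending on $n$. Theorem \ref{main} gives a constant that grows more slowly than $\sqrt n$.

\begin{cor}\label{L1}
Let $f,g$ be log-concave probability densities on $\R^n$. Suppose that $h(\frac{x+y}{2})\geq\sqrt{f(x)g(y)}$ for all $x,y$, and that $\int h\leq1+\e$, where $\e\in(0,1]$. Then
\[
\inf_{u\in\R^n}\int|f(x-u)-g(x)|\dd x\leq Cn^{7/16}\e^{1/16}.
\]
\end{cor}

\noindent Indeed, the pair is $(\e/n)$-extremal, so the supremum $\rho$ of the integrals $\int\sqrt{f_{1,u}\,g}$ satisfies $1-\rho\leq Cn^{7/8}\e^{1/8}$. By the Cauchy-Schwarz inequality, the infimum above is at most $2\sqrt{1-\rho^2}$.

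Second, we consider intersections of symmetric convex sets. For the Gaussian measure, Royen's theorem \cite{R} gives $\mu(A\cap B)\geq\mu(A)\mu(B)$. This is false for general even log-concave probability measures (see Example \ref{ex2}), and the argument of Rogers and Shephard recovers it only up to a factor $2^{-n}$. For large sets the loss is in fact subexponential.

\begin{cor}\label{corr}
Let $\mu$ be a probability measure on $\R^n$ with an even log-concave density. Let $A,B$ be symmetric convex sets with $\mu(A),\mu(B)\geq\alpha$, where $e^{-n}\leq\alpha<1$. Then
\[
\mu(A\cap B)\geq\alpha\exp\Big(-Cn^{5/6}\log^{1/6}\frac1\alpha\Big).
\]
\end{cor}

\noindent Since $\mu(\frac{A+B}{2})\leq1$, this is Theorem \ref{measure} with $\delta=\frac1n\log\frac1\alpha$.

Third, the volume of the difference body detects central symmetry uniformly in the dimension.

\begin{cor}
Let $K\subset\R^n$ be a convex body with $\vol_n(K-K)\leq(2e^\delta)^n\vol_n(K)$, where $\delta\in(0,1]$. Then $K$ contains a convex body with a center of symmetry whose volume is at least $e^{-Cn\delta^{1/8}}\vol_n(K)$.
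\end{cor}

\noindent To see this, apply Theorem \ref{main}(b) to the uniform densities on $K$ and $-K$, and note that $K\cap(u-K)$ is symmetric about $u/2$.

Finally, we turn to the isoperimetric-type inequality of \cite[Corollary 4]{LMNZ}. Let $\mu$ have density $e^{-V}$, where $V$ is even, convex and of class $C^1$. As in that paper, put
\[
V_1^\mu(A,B)=\frac1n\liminf_{\e\to0^+}\frac{\mu(A+\e B)-\mu(A)}{\e},\qquad M_\mu(A)=\int_A\scal{x}{\nabla V(x)}\dd\mu(x).
\]

\begin{cor}\label{iso}
For all symmetric convex bodies $A,B\subset\R^n$, with $m$ as in Definition \ref{defDelta},
\[
V_1^\mu(A,B)+\frac1nM_\mu(A)\geq\mu(A)^{1-1/n}\Big(\mu(B)^{1/n}+c\,m\,\Delta_\mu(A,B)^{12}\Big).
\]
\end{cor}

\noindent We follow the derivation in \cite{LMNZ}, starting from Theorem \ref{dimstab}. Let $A_\e=A/(1-\e)$ and let $m_\e$ be the value of $m$ for the pair $(A_\e,B)$. For $\e\in(0,1/2)$,
\[
\mu(A+\e B)^{1/n}\geq(1-\e)\mu(A_\e)^{1/n}+\e\mu(B)^{1/n}+c\,\e\,m_\e\,\Delta_\mu(A_\e,B)^{12}.
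\]
The quantities $m_\e$ and $\Delta_\mu(A_\e,B)$ are continuous in $\e$, and the derivative of $t\mapsto\mu(tA)$ at $t=1$ equals $n\mu(A)-M_\mu(A)$. It remains to subtract $\mu(A)^{1/n}$, divide by $\e$ and let $\e\to0^+$.

\section{Examples and open problems}

We begin with the equality case in \eqref{dimBM}.

\begin{rem}
Suppose that equality holds in \eqref{dimBM} for some $\lambda\in(0,1)$, and that $\mu(A)\leq\mu(B)$. Then Theorem \ref{dimstab} gives $\Delta_\mu(A,B)=0$, that is, $\mu(A\setminus\theta B)=0$ for $\theta=(\mu(A)/\mu(B))^{1/n}$. In particular, if the two measures are equal, then $A$ and $B$ coincide up to a $\mu$-null set.
\end{rem}

The next two examples limit the possible improvements of our results.

\begin{ex}\label{ex1}
Let $n$ be even and $s>0$. Let $P=[-\frac12,\frac12]^{n/2}$, and put
\[
K=e^sP\times e^{-s}P,\qquad L=e^{-s}P\times e^sP.
\]
Then $\delta(K,L)=\log\cosh s\leq s^2/2$ and $\omega(K,L)=e^{-s}$, so \eqref{Dar} is an equality. Thus the exponents $1/8$ and $1/6$ in Theorems \ref{main} and \ref{measure} cannot be raised above $1/2$, and the powers $8$ and $12$ in Theorems \ref{volume} and \ref{dimstab} cannot be lowered below $2$. The choice $s=1/n$ shows that in an estimate $1-\omega^n\leq C(n)\sqrt\delta$ the constant is at least of order $n$.
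\end{ex}

\begin{ex}\label{ex2}
Let $\mu$ be the uniform probability measure on the unit Euclidean ball of $\R^{n/2}\times\R^{n/2}$, and let
\[
A=\Big\{(x,y):\ |x|^2\leq\frac12-\frac1{\sqrt n}\Big\},\qquad B=\Big\{(x,y):\ |y|^2\leq\frac12-\frac1{\sqrt n}\Big\}.
\]
Under $\mu$ the variable $|x|^2$ has the beta distribution with parameters $n/4$ and $n/4+1$. By the central limit theorem, $\mu(A)=\mu(B)\geq1/20$ for large $n$. However, $A\cap B$ lies in the ball of radius $(1-2/\sqrt n)^{1/2}$, so $\mu(A\cap B)\leq e^{-\sqrt n}$. Hence the power $n^{5/6}$ in Corollary \ref{corr} cannot be replaced by anything smaller than $\sqrt n$.
\end{ex}

The following problems remain open.

\begin{que*}
Let $(f,g)$ be a $\delta$-extremal pair, with $\delta\in(0,1]$.
\begin{itemize}
\item For log-concave $f$ and $g$, does \eqref{concl} hold with $r=1$ and $\eta=\sqrt\delta$? For bodies of equal volume this would give Dar's inequality \eqref{Dar} up to an absolute constant in the remainder.
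\item Does some dimension-free bound of the form \eqref{concl} hold when neither function is log-concave?
\item Does Theorem \ref{dimstab} hold with $\Delta_\mu(A,B)^2$ in place of $\Delta_\mu(A,B)^{12}$?
\end{itemize}
\end{que*}

\end{document}
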